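# Approximate Min-Cut Queries Between Sets Need Only Subexponential Space

Claude

*Autonomous unpublished manuscript*

## Abstract

A cut-equivalent tree stores the minimum cuts between all pairs among $k$ terminals in $O(k)$ words. We study the same task for *sets*: preprocess an undirected edge-weighted graph, so as to report the minimum cut value for any queried bipartition of its terminals. Exact answers require $2^{\Omega(k)}$ words, while polynomial space suffices for approximation $O(\log k/\log\log k)$ (Moitra, FOCS 2009). For a constant approximation, no bound in terms of $k$ was known to improve substantially on the table of all answers.

We show that $\mathrm{poly}(k)\cdot s$ space suffices for approximation $O(\log k/\log\log s)$, with $\mathrm{poly}(k)$ query time. In particular, for every fixed $\varepsilon>0$, a constant approximation is achieved in space $2^{O(k^\varepsilon)}$. We also obtain constant-quality vertex cut sparsifiers with $2^{2^{O(k^\varepsilon)}}$ nodes, where the previous bound was $2^{2^{\Theta(k)}}$.

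Both results follow from a structural theorem. In every graph, an $O(\log k/\log r)$-approximate maximum flow can be chosen for every query so that the flow on each edge is an average of bounded functions, each reading only $r$ bits of the query.

## 1 Introduction

Let $G=(V,E,c)$ be an undirected graph with $n$ nodes, $m$ edges and capacities in $\{1,\dots,U\}$, and let $K\subseteq V$ be a set of $k$ *terminals*. How much of $G$ must be remembered in order to answer minimum-cut queries about the terminals?

For a query consisting of two terminals, the answer is $O(k)$ words, by the cut-equivalent tree of Gomory and Hu [GH61]. Abboud, Krauthgamer and Trabelsi [AKT20] showed that such trees are essentially optimal also in construction time, and it is now known how to build them in almost-linear time [ALPS23, AKL+25].

Much less is known when a query is a *set* $A\subset K$ and asks for the minimum capacity of a cut separating $A$ from $K\setminus A$. These are the values needed to replace a piece of a graph by a smaller one, and they underlie the bounded-treewidth data structure [ACZ98] used in [AKT20]. One can store the entire graph, whose size is not bounded in terms of $k$, or tabulate all $2^{k-1}-1$ answers. For exact answers, $2^{\Omega(k)}$ words are necessary [KR13].

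Moitra [Moi09] proved that approximation helps dramatically. There is a graph on $K$ alone that approximates all these values within factor $O(\log k/\log\log k)$, and it can be found in polynomial time [CLLM10, EGK+10, MM10]. However, a graph on $K$ must lose a factor $\Omega(\sqrt{\log k}/\log\log k)$ in the worst case [MM10].

Better factors are known with size polynomial in the total capacity at the terminals [Chu12, KW12], and with size near-linear in $k$ for quasi-bipartite graphs [AGK14, JLLS23] and planar graphs [CT24]. For general graphs and capacities, to the best of our knowledge, every known constant-factor representation has size $2^{\Omega(k)}$.

**Open Question 1.** *Can all terminal cut values be stored within a constant factor using $2^{o(k)}$ words?*

One may further require the representation to be a graph, possibly with non-terminal nodes, called a *cut sparsifier*. The tradeoff between its quality and its size is a central problem in graph compression; see [AGK14, CT24], and [CTY26] for recent lower bounds on contraction-based flow sparsifiers. Exact sparsifiers with $2^{2^{\Theta(k)}}$ nodes exist [HKNR98], and a doubly-exponential size is necessary for exact sparsifiers obtained by contractions [KPZ19]. Here too, allowing a constant factor was not known to help.

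**Open Question 2.** *Does every graph have a constant-quality cut sparsifier with $2^{2^{o(k)}}$ nodes?*

### 1.1 Our Results

We answer both questions positively. The first answer is part of a tradeoff that covers the entire range of space bounds $k\le s<2^k$.

**Informal Theorem 1** (see Theorem 3.1). *There is a data structure of size $\mathrm{poly}(k)\cdot s$ that reports the minimum cut value of any bipartition of the terminals, in time $\mathrm{poly}(k)$ and with approximation*
$$O\!\left(\frac{\log k}{\log\log s}\right).$$

For $s=\mathrm{poly}(k)$ this matches Moitra's factor. For $s=2^{k^\varepsilon}$ the factor is $O(1/\varepsilon)$. The data structure is a cut-equivalent tree in which every edge carries $\mathrm{poly}(k)$ lookup tables, each indexed by $\log s$ bits of the query. It can also be built without enumerating the queries.

**Corollary 1.1** (Section 3). *For every fixed $\varepsilon>0$, one can construct in randomized time $2^{O(k^\varepsilon)}\cdot\mathrm{poly}(m,\log U)$ a data structure of size $2^{O(k^\varepsilon)}$ that answers these queries in time $\mathrm{poly}(k)$ with approximation $O(1/\varepsilon)$.*

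**Corollary 1.2** (Section 4). *For every fixed $\varepsilon>0$, every graph has a cut sparsifier of quality $O(1/\varepsilon)$ with $2^{2^{O(k^\varepsilon)}}$ nodes.*

**Flows that read few terminals.** Behind these results is a statement about how a near-optimal flow depends on the query. Encode the query as $x\in\{0,1\}^K$, and call a function of $x$ an *$r$-junta* if it depends on at most $r$ coordinates.

**Informal Theorem 2** (see Theorem 2.1). *One can assign to every edge $e$ an average of $r$-juntas with values in $[-c_e,c_e]$, so that for every query the resulting numbers form an $O(\log k/\log r)$-approximate maximum flow. Moreover, a polynomial of degree $r$ approximates the minimum cut value within the same factor, for every query.*

We do not know whether polynomial space suffices for a constant factor, or whether subexponential space suffices for factors arbitrarily close to $1$.

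### 1.2 Preliminaries

We assume that $G$ is connected, and fix an integer $r$ with $3\le r<k$. A word has $\Theta(\log(nU))$ bits.

For disjoint $A,B\subseteq K$, let $\mathrm{mincut}(A,B)$ be the minimum capacity of a cut separating $A$ from $B$. For $x\in\{0,1\}^K$ let $F(x)=F_G(x):=\mathrm{mincut}(x^{-1}(1),x^{-1}(0))$, which is $0$ for constant $x$. A graph $H$ containing $K$, with real capacities, is a *cut sparsifier of quality $q$* if $F_G\le F_H\le qF_G$.

Orient the edges arbitrarily. For node values $f$ and an edge $e=(v,w)$, let $\nabla_e f:=f_v-f_w$. For edge values $\varphi$, let $\mathrm{div}\,\varphi(v)$ be the net flow out of $v$. Then
$$\sum_v f_v\,\mathrm{div}\,\varphi(v)=\sum_e\varphi_e\nabla_e f. \tag{1.1}$$
If $f:V\to\mathbb R$ equals $1$ on $A$ and $0$ on $B$, then cutting at a uniformly random threshold in $(0,1)$ shows that
$$\mathrm{mincut}(A,B)\le\sum_e c_e|\nabla_e f|. \tag{1.2}$$

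A *pattern* of width $|R|$ is an assignment $\alpha\in\{0,1\}^R$ for some $R\subseteq K$, and $\chi_\alpha(x)$ is the indicator of $x_R=\alpha$. We use three sets of real functions on $\{0,1\}^K$:

- $\mathcal P_r$ is the span of the $r$-juntas, i.e., the polynomials of degree at most $r$.
- $\mathcal C_r$ is the cone of sums of nonnegative $r$-juntas.
- $\mathcal B_r$ is the convex hull of the $r$-juntas with values in $[-1,1]$.

The last two have linear descriptions of size $k^{O(r)}$. Indeed, consider representations $p=\sum_\alpha w_\alpha\chi_\alpha$ over patterns of width at most $r$. Then $p\in\mathcal C_r$ iff one can take all $w_\alpha\ge0$. Likewise, $p\in\mathcal B_r$ iff one can take $|w_\alpha|\le t_R$ for $\alpha\in\{0,1\}^R$, with $\sum_R t_R\le1$. Identities between polynomials are checked on their multilinear coefficients.

A linear functional on $\mathcal P_r$ is *positive* if it is nonnegative on $\mathcal C_r$. Up to scaling, these are the pseudo-expectations of the Sherali–Adams hierarchy [SA90]. We equip the space $\mathcal P_r^*$ of all linear functionals with the norm
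$$\|Y\|:=\max_{p\in\mathcal B_r}Y(p)=\max_{|R|\le r}\sum_{\alpha\in\{0,1\}^R}|Y(\chi_\alpha)|.$$

## 2 Flows and Cuts of Low Degree

In this section we prove the structural theorem, assuming an extension theorem whose proof appears in Section 5.

**Theorem 2.1.** *There is an integer $q=O(\log k/\log r)$, depending only on $k$ and $r$, for which the following holds. Given $G$ and $K$, one can compute deterministically, in time $\mathrm{poly}(m,k^r,\log U)$, polynomials $u_v,\varphi_e,P_e\in\mathcal P_r$ for all nodes $v$ and edges $e$, with $u_i=x_i$ for $i\in K$, such that:*

- **(L1)** *$P_e-\nabla_e u$ and $P_e+\nabla_e u$ belong to $\mathcal C_r$ for every edge $e$;*
- **(L2)** *$\varphi_e\in qc_e\cdot\mathcal B_r$ for every edge $e$;*
- **(L3)** *$\mathrm{div}\,\varphi(v)=0$ for every $v\notin K$;*
- **(L4)** *$\mathrm{val}-P\in\mathcal C_{r+1}$, where $\mathrm{val}:=\sum_{i\in K}x_i\,\mathrm{div}\,\varphi(i)$ and $P:=\sum_e c_eP_e$.*

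*Consequently, every $x\in\{0,1\}^K$ satisfies*
$$F(x)\ \le\ \sum_e c_e|\nabla_e u(x)|\ \le\ P(x)\ \le\ \mathrm{val}(x)\ \le\ qF(x). \tag{2.1}$$

Thus $u(x)$ is a fractional cut of capacity at most $qF(x)$, and $\varphi(x)/q$ is a feasible flow that sends at least $F(x)/q$ net units from $x^{-1}(1)$ to $x^{-1}(0)$.

### 2.1 Overview

**The dual task.** As in [Moi09], duality reduces the problem to handling a distribution over cuts. Think of a random cut, and let the distance between two nodes be the probability that it separates them. Every node must predict its own side by looking at the sides of a few terminals. The predictions of two nodes at distance $\ell$ should differ by at most $q\ell$ in expectation.

**Why copying a terminal loses a logarithm.** In the $0$-extension method [CKR04, FHRT03], and in the related extension theorem of Lee and Naor [LN05], a node copies a random nearby terminal. Suppose the nearest terminal is at distance $\rho$. In the basic analysis, moving the node by $\ell$ changes its choice with probability about $(\ell/\rho)\log k$, and each change costs about $\rho$.

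**Our strategy.** Each node gives every terminal a random score, using exponential clocks [BNS13, MPX13]. For a threshold $\theta$, it reads *all* terminals of score at most $\theta$, computes the conditional probability of its own side, and rounds it smoothly. It then averages this prediction over all thresholds at which between $1$ and $r$ terminals are read. These thresholds typically form an interval of length $\Omega(\log r)$. Conditioning on a few variables is standard in rounding convex hierarchies (e.g., [BRS11]). The difficulty here is that neighboring nodes condition on different sets.

**Interleaving.** Moving a node by $\ell$ may change its sets in many places, and we cannot afford to pay for each change. However, each score moves by at most $\eta\approx(\ell/\rho)\log k$, so the old set at threshold $\theta$ is contained in the new set at threshold $\theta+\eta$. Hence the average of any *monotone* set function changes by only an $O(\eta/\log r)$ fraction of its range.

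**Making the cost monotone.** We write the correlation of a prediction with any bounded test as a difference of two monotone set functions, each of range $O(\rho)$. Their monotonicity follows from Jensen's inequality for an explicit convex function of two variables, in the spirit of Burkholder's method [Bur84]. The total cost is then $O(\rho\eta/\log r)=O(\ell\log k/\log r)$.

### 2.2 Analysis of the Linear Program

The dual task is solved by the next theorem. In the picture above, $\Lambda$ is the expectation over the random cut, and a node with side $f\in\{0,1\}$ is the functional $p\mapsto\mathbb E[f\cdot p(x)]$. The functional $S$ plays the role of the bounded test.

**Theorem 2.2** (Extension by juntas). *Let $\Lambda\in\mathcal P_{r+1}^*$ satisfy $\Lambda(\chi_\alpha)>0$ for all patterns of width at most $r+1$. For $i\in K$, define $Y_i\in\mathcal P_r^*$ by $Y_i(p):=\Lambda(x_ip)$. Then there is a map $u:\mathcal P_r^*\to\mathcal P_r$ with $u(Y_i)=x_i$ for all $i$, such that*
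$$S\big(u(Y)-u(Y')\big)\le q\,\|Y-Y'\|$$
*for all $Y,Y'\in\mathcal P_r^*$ and every $S\in\mathcal P_r^*$ that satisfies $|S(\chi_\alpha)|\le\Lambda(\chi_\alpha)$ on patterns of width at most $r$. Here $q=\lceil C\log k/\log r\rceil$ for an absolute constant $C$.*

*Proof of Theorem 2.1.* We first derive (2.1). Its first three inequalities follow from (1.2), (L1) and (L4), respectively. For the last one, let $f\in\{0,1\}^V$ be a minimum cut that agrees with $x$ on $K$. By (L3), (1.1) and (L2),
$$\mathrm{val}(x)=\sum_e\varphi_e(x)\nabla_e f\le qF(x).$$

Conditions (L1)–(L4) form a linear program of size $m\cdot k^{O(r)}$, so it remains to prove that it is feasible. Suppose it is not.

Let the $P_e$, and the $u_v$ for $v\notin K$, range over $\mathcal P_r$, and let $\varphi$ range over the polytope (L2). The tuple of expressions in (L1), (L3) and (L4) then ranges over a polyhedron that is disjoint from the polyhedral cone $\mathcal C_r^{2m}\times\{0\}^{n-k}\times\mathcal C_{r+1}$. Disjoint polyhedra can be strongly separated. Hence there are positive functionals $A_e^+,A_e^-$ on $\mathcal P_r$, functionals $Y_v\in\mathcal P_r^*$ for $v\notin K$, and a positive functional $\Lambda$ on $\mathcal P_{r+1}$, such that throughout this range,
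$$\sum_e\Big[A_e^+(P_e-\nabla_e u)+A_e^-(P_e+\nabla_e u)\Big]+\sum_{v\notin K}Y_v(\mathrm{div}\,\varphi(v))+\Lambda(\mathrm{val}-P)\le-1. \tag{2.2}$$

Since $P_e$ is unconstrained, $A_e^++A_e^-=c_e\Lambda$ on $\mathcal P_r$. Therefore $S_e:=(A_e^+-A_e^-)/c_e$ satisfies $|S_e(\chi_\alpha)|\le\Lambda(\chi_\alpha)$.

For terminals set $Y_i(p):=\Lambda(x_ip)$. The terms of (2.2) that involve $\varphi$ sum to
$$\sum_{v\in V}Y_v(\mathrm{div}\,\varphi(v))=\sum_{e=(v,w)}(Y_v-Y_w)(\varphi_e).$$
Maximizing over (L2), we find that every choice of $u$ with $u_i=x_i$ satisfies
$$q\sum_{e=(v,w)}c_e\|Y_v-Y_w\|+1\ \le\ \sum_e c_eS_e(\nabla_e u). \tag{2.3}$$

Now add to $\Lambda$ a small positive multiple of the expectation under the uniform distribution, and update the $Y_i$, $i\in K$, accordingly. This makes $\Lambda$ strictly positive on patterns and preserves the bounds on $S_e$. If the multiple is small enough, then (2.3) still holds with $1/2$ in place of $1$.

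Apply Theorem 2.2 and take $u_v:=u(Y_v)$. Every edge $e=(v,w)$ then satisfies $S_e(\nabla_e u)\le q\|Y_v-Y_w\|$, a contradiction. ∎

## 3 Algorithm for a Tree-Like Data Structure

**Theorem 3.1.** *Given $G$ and $K$, one can construct in randomized time $\mathrm{poly}(m,k^r,\log U)$ a data structure of $O(k)$ words and $\mathrm{poly}(k)\cdot2^r$ additional bits. It answers a query $x\in\{0,1\}^K$ in time $\mathrm{poly}(k)$. With probability at least $1-2^{-k}$, the answer lies in $[F(x),(2q+1)F(x)]$ simultaneously for all $x$, where $q=O(\log k/\log r)$.*

Informal Theorem 1 follows by taking $r=\max\{3,\lfloor\log_2 s\rfloor\}$, and Corollary 1.1 by taking $r=\max\{3,\lfloor k^{\varepsilon/2}\rfloor\}$.

*Proof.* We estimate $\mathrm{val}(x)$ by sampling, and use a cut-equivalent tree to keep the error proportional to $F(x)$.

**Preprocessing.** Compute $\varphi$ by Theorem 2.1. Compute also a cut-equivalent tree $T$ on $K$ [GH61]. That is, for each tree edge $ij$, the component $K_{ij}$ of $T-ij$ that contains $i$ equals $W_{ij}\cap K$ for some minimum $ij$-cut $W_{ij}\subset V$. Denote the capacity of this cut by $\tau_{ij}$, and define
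$$\Phi_{ij}:=\sum_{l\in K_{ij}}\mathrm{div}\,\varphi(l).$$

By (L3), $\Phi_{ij}$ is the net flow out of $W_{ij}$, which is a signed sum of $\varphi_e$ over the edges of that cut. By (L2), it follows that $\Phi_{ij}\in q\tau_{ij}\cdot\mathcal B_r$. The solution of the linear program thus provides an explicit distribution over $[-1,1]$-valued $r$-juntas whose mean is $\Phi_{ij}/(q\tau_{ij})$.

Draw $J:=32q^2k^3$ independent juntas from this distribution. Round each entry of their truth tables randomly to $\pm1$, preserving its expectation. Store $T$, the values $\tau_{ij}$, and all the tables together with their index sets.

**Queries.** Let $a_{ij}(x)$ be the average of the $J$ tables of edge $ij$ at $x$. Return $2Z(x)$, where
$$Z(x):=\sum_{ij\in T}(x_i-x_j)\,q\tau_{ij}\,a_{ij}(x).$$

**Correctness.** The quantities $\mathrm{div}\,\varphi(l)$, $l\in K$, sum to zero, and $\Phi$ is the flow on $T$ that has these divergences. Applying (1.1) to $T$ gives
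$$\mathrm{val}(x)=\sum_{ij\in T}(x_i-x_j)\Phi_{ij}(x).$$

By Hoeffding's inequality, $a_{ij}(x)$ deviates from its mean by more than $1/(2qk)$ with probability at most $2e^{-4k}$. By a union bound, with probability at least $1-2^{-k}$ this happens for no tree edge and no $x$.

Only tree edges with $x_i\ne x_j$ contribute to the two sums. Each of them satisfies $\tau_{ij}\le F(x)$, because a cut for $x$ separates $i$ from $j$. Hence $|Z(x)-\mathrm{val}(x)|\le F(x)/2$, and (2.1) gives $F(x)\le2Z(x)\le(2q+1)F(x)$.

**Time and space.** There are $O(q^2k^4)$ tables of at most $2^r$ bits each, and a query reads one entry from each table. ∎

Queries that leave some terminals unassigned can also be answered, with a larger query time.

**Theorem 3.2.** *One can construct deterministically, in time $\mathrm{poly}(m,k^r,\log U)$, a data structure of $k^{O(r)}$ words that, given disjoint nonempty $A,B\subset K$, returns a $(q+1)$-approximation of $\mathrm{mincut}(A,B)$ in time $\mathrm{poly}(k^r,\log(nU))$.*

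*Proof.* Adding the two conditions in (L1) gives $P=\sum_\alpha w_\alpha\chi_\alpha$ with $w_\alpha\ge0$, and (2.1) gives $w_\alpha\le qmU$. Let $N=k^{O(r)}$ be the number of patterns. Round each $w_\alpha$ up to a multiple of $1/N$, and store the resulting polynomial $\tilde P$. Then $\tilde P-P\in\mathcal C_r$ and $\tilde P\le P+1$.

Given $A$ and $B$, return the minimum of $\Lambda(\tilde P)$ over positive $\Lambda\in\mathcal P_r^*$ such that $\Lambda(x_i)=1$ on $A$ and $\Lambda(x_i)=0$ on $B$. This is a linear program of size $k^{O(r)}$.

Let $x$ be the restriction to $K$ of a minimum cut between $A$ and $B$. Evaluation at $x$ is a feasible $\Lambda$, so the answer is at most $qF(x)+1\le(q+1)\,\mathrm{mincut}(A,B)$.

Conversely, for a feasible $\Lambda$ let $f_v:=\Lambda(u_v)$. By (L1), $|\nabla_e f|\le\Lambda(P_e)$. Then (1.2) gives $\mathrm{mincut}(A,B)\le\Lambda(P)\le\Lambda(\tilde P)$. ∎

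## 4 Constant-Quality Cut Sparsifiers

**Theorem 4.1.** *Let $D:=\dim\mathcal P_r\le(k+1)^r$. Every graph has a cut sparsifier of quality $q=O(\log k/\log r)$ with at most $k+2^{k+D+1}$ nodes.*

Corollary 1.2 is the case $r=\max\{3,\lfloor k^{\varepsilon/2}\rfloor\}$. We use the contraction of [HKNR98] and the minimax argument of [Moi09]. The role of Theorem 2.1 is to show that a contraction needs to respect only $D+1$ cuts.

*Proof.* Let $\mathcal H$ be the finite family of graphs obtained from $G$ by merging its non-terminals into at most $2^{D+1}$ nodes. Every $H\in\mathcal H$ satisfies $F_H\ge F_G$.

Let $\pi$ be any distribution over non-constant queries, and set $\mu(x):=\pi(x)/F_G(x)$. Write $\mu(p):=\sum_x\mu(x)p(x)$. By Carathéodory's theorem for cones, there are nonnegative weights $\mu'$, supported on at most $D+1$ queries, such that $\mu'(p)=\mu(p)$ for all $p\in\mathcal P_r$ and also for $p=F_G$.

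Fix a minimum cut in $G$ for each query in this support. Merge the non-terminals that lie on the same side of all these cuts. The result is a graph $H\in\mathcal H$ with $F_H=F_G$ on the support of $\mu'$. Let $P_H\in\mathcal P_r$ be the polynomial that Theorem 2.1 gives for $H$. Then
$$\mathbb E_{x\sim\pi}\frac{F_H(x)}{F_G(x)}=\mu(F_H)\le\mu(P_H)=\mu'(P_H)\le q\,\mu'(F_H)=q\,\mu'(F_G)=q\,\mu(F_G)=q.$$

By the minimax theorem, some distribution over $\mathcal H$ satisfies $\mathbb E_H F_H(x)\le qF_G(x)$ for all $x$. By Carathéodory's theorem, we may assume that it is supported on at most $2^k$ graphs. Scale the capacities of each graph by its probability, and glue the graphs along $K$. Their non-terminals are disjoint, so the cut function of the glued graph is $\mathbb E_H F_H$. ∎

## 5 Extension by Juntas

In this section we prove Theorem 2.2. Write $\lambda_\alpha:=\Lambda(\chi_\alpha)$. All sets $R\subseteq K$ below have size at most $r$, and $\sum_\alpha$ ranges over $\{0,1\}^R$.

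Fix $S$ as in the theorem, and let $s_\alpha:=S(\chi_\alpha)/\lambda_\alpha\in[-1,1]$. The construction of $u$ will not depend on $S$.

### 5.1 The Construction

**Predicting from a fixed set.** Define $\psi(z):=3z^2-2z^3$ on $[0,1]$, with $\psi=0$ to the left of this interval and $\psi=1$ to its right. This function is continuously differentiable and $\frac32$-Lipschitz. For $Y\in\mathcal P_r^*$ let $z_\alpha:=Y(\chi_\alpha)/\lambda_\alpha\in\mathbb R$, and define the junta
$$g_R^Y:=\sum_\alpha\psi(z_\alpha)\chi_\alpha .$$
Since $S(g_R^Y)=\sum_\alpha\lambda_\alpha s_\alpha\psi(z_\alpha)$, all $Y,Y'$ satisfy
$$|S(g_R^Y-g_R^{Y'})|\le\tfrac32\|Y-Y'\|. \tag{5.1}$$

Write $d_i:=\|Y-Y_i\|$. If $i\in R$, then $Y_i(\chi_\alpha)=\alpha_i\lambda_\alpha$, and hence $g_R^{Y_i}=x_i$. Therefore, for $i\in R$,
$$\sum_\alpha\lambda_\alpha|z_\alpha-\alpha_i|\le d_i,\qquad |S(g_R^Y-x_i)|\le\tfrac32d_i. \tag{5.2}$$
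Taking $R=\{i,j\}$ also shows that the $Y_i$ are distinct, and that
$$|S(x_i-x_j)|\le\tfrac32\|Y_i-Y_j\|. \tag{5.3}$$

**Choosing the sets.** Let $\beta:=2+\ln k$. Let $\xi=(\xi_i)_{i\in K}$ be independent exponential random variables of mean $1$, shared by all $Y$. Put $\rho:=\min_i d_i$.

If $\rho=0$, then $Y=Y_i$ for a unique $i$. We call $i$ the *leader* of $Y$ and set $u_\xi(Y):=x_i$.

Otherwise, give each terminal $i$ the score
$$\sigma_i:=\ln\xi_i+\beta\ln d_i .$$
Almost surely the scores are distinct. The leader is the terminal of smallest score. Denote this score by $a$, and denote the $(r+1)$-st smallest score by $a+\gamma$. For $\theta\in[a,a+\gamma)$, the set $R(\theta):=\{i:\sigma_i\le\theta\}$ contains the leader and has size at most $r$. Define
$$u_\xi(Y):=\frac1\gamma\int_a^{a+\gamma}g^Y_{R(\theta)}\,d\theta .$$

In both cases, let $u(Y):=\mathbb E_\xi\,u_\xi(Y)$. Then $u(Y)\in\mathcal P_r$ and $u(Y_i)=x_i$.

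### 5.2 Analysis

We first show that the leader is nearby and the interval of thresholds is long.

**Lemma 5.1.** *The leader $i$ satisfies $\mathbb E\,d_i^2\le9\rho^2$. If $\rho>0$, then also $\mathbb E\,\gamma^{-2}=O(1/\ln^2r)$.*

*Proof.* Assume $\rho>0$, as otherwise there is nothing to prove. The variables $e^{\sigma_l}$ are independent exponentials with rates $d_l^{-\beta}$. Hence $l$ is the leader with probability $d_l^{-\beta}/\sum_j d_j^{-\beta}\le(\rho/d_l)^\beta$.

A terminal with $d_l>e\rho$ contributes at most $\rho^2(\rho/d_l)^{\ln k}\le\rho^2/k$ to $\mathbb E\,d_i^2$. The other terminals contribute at most $e^2\rho^2$ in total. This proves the first bound.

For the second bound, scale the rates to sum to $1$, which does not change $\gamma$. Conditioned on the order of the variables $e^{\sigma_l}$, their successive spacings (starting from $0$) are independent exponentials. The first has rate $1$, and the others have rate at most $1$. Thus $e^\gamma\ge(E_0+\dots+E_r)/E_0$ for independent exponentials $E_0,\dots,E_r$ of mean $1$.

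The ratio $E_0/(E_0+\dots+E_r)$ has distribution $\mathrm{Beta}(1,r)$, and so
$$\Pr[\gamma\le t]\le(1-e^{-t})^r.$$
Let $t_0:=\frac12\ln r$. For $t\le t_0$, this probability is at most $t^3e^{-(r-3)/\sqrt r}$. Therefore
$$\mathbb E\,\gamma^{-2}=\int_0^\infty2t^{-3}\Pr[\gamma\le t]\,dt\le2t_0e^{-(r-3)/\sqrt r}+t_0^{-2}=O(1/\ln^2r).\qquad∎$$

The next lemma is the main step.

**Lemma 5.2** (Monotone decomposition). *For every $Y$ there are set functions $W_+$ and $W_-$, nondecreasing on sets of size at most $r$, such that*
$$S(g_R^Y)=\tfrac12\big(W_+(R)-W_-(R)\big).$$
*Moreover, for any terminals $i,j$, the values of each of these functions on sets containing $i$ or $j$ lie in an interval of length $68(d_i+d_j)$.*

*Proof.* Let $y(z):=\max\{z(1-z),0\}$. Let $h(z)$ equal $-z$ for $z\le0$, $z^2-z$ on $[0,1]$, and $z-1$ for $z\ge1$. On the strip $[-1,1]\times\mathbb R$ define
$$H_\pm(s,z):=s^2y(z)^2+30\,h(z)\pm s\,\psi(z).$$

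We claim that $H_\pm$ is convex. It is continuously differentiable, and it is affine on each of the regions $z\le0$ and $z\ge1$. For $0<z<1$ we have $\psi'=6y$, $|y'|\le1$ and $y\le\frac14$, hence
$$\begin{aligned}
\partial_{ss}H_\pm&=2y^2,\\
|\partial_{sz}H_\pm|&=|4syy'\pm6y|\le10y,\\
\partial_{zz}H_\pm&=s^2\big(2(y')^2-4y\big)+60\pm6sy'\ge53 .
\end{aligned}$$
Since $2\cdot53\ge10^2$, the Hessian is positive semidefinite there. Along any segment, the derivative of $H_\pm$ is thus continuous, and it is nondecreasing on each of at most three pieces. This proves the claim.

Define
$$W_\pm(R):=\sum_\alpha\lambda_\alpha H_\pm(s_\alpha,z_\alpha).$$
The stated identity is immediate.

Suppose $R\subseteq R'$ and $\alpha\in\{0,1\}^R$. Then $\chi_\alpha$ is the sum of $\chi_{\alpha'}$ over the extensions $\alpha'$ of $\alpha$ to $R'$. By linearity of $\Lambda$, $S$ and $Y$, the point $(s_\alpha,z_\alpha)$ is the convex combination of the points $(s_{\alpha'},z_{\alpha'})$ with weights $\lambda_{\alpha'}/\lambda_\alpha$. Jensen's inequality gives $W_\pm(R)\le W_\pm(R')$.

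It remains to bound the range. Both $y(z)^2$ and $|h(z)|$ are at most $\min\{|z|,|z-1|\}$. By (5.2), every $l\in R$ therefore satisfies
$$|W_\pm(R)\mp S(x_l)|\le31d_l+\tfrac32d_l .$$
By (5.3), $|S(x_i-x_j)|\le\frac32(d_i+d_j)$. So if $R$ contains $i$ or $j$, then $W_\pm(R)$ is within $34(d_i+d_j)$ of $\pm S(x_i)$. ∎

From now on we compare two functionals $Y$ and $Y'$ under the same $\xi$. Primes mark the quantities defined from $Y'$.

**Lemma 5.3** (Interleaving). *Suppose that $|\sigma_l-\sigma'_l|\le\eta$ for all $l\in K$. Let $W$ be nondecreasing on sets of size at most $r$, and suppose its values on all the sets $R(\theta)$ and $R'(\theta)$ lie in an interval of length $\Delta$. Let $M$ be the average of $W(R(\theta))$ over $[a,a+\gamma)$, and let $M'$ be the average of $W(R'(\theta))$ over $[a',a'+\gamma')$. Then*
$$M-M'\le4\eta\Delta/\gamma .$$

*Proof.* By adding a constant to $W$, assume that the interval is $[0,\Delta]$. Each order statistic of the scores moves by at most $\eta$. Thus $|a-a'|\le\eta$ and $|(a+\gamma)-(a'+\gamma')|\le\eta$, and in particular $\gamma'\le\gamma+2\eta$.

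It follows that $\theta+\eta\in[a',a'+\gamma')$ for all $\theta\in[a,a+\gamma)$ outside a set of measure at most $2\eta$. For these $\theta$ we have $R(\theta)\subseteq R'(\theta+\eta)$, and so $W(R(\theta))\le W(R'(\theta+\eta))$. Integrating,
$$\gamma M\le\gamma'M'+2\eta\Delta\le\gamma M'+4\eta\Delta .\qquad∎$$

*Proof of Theorem 2.2.* Let $\ell:=\|Y-Y'\|$ and $\rho_0:=\min\{\rho,\rho'\}$. By the triangle inequality, $|d_l-d'_l|\le\ell$ for all $l$, and hence $|\rho-\rho'|\le\ell$. Let $i$ and $j$ be the random leaders of $Y$ and $Y'$, respectively. There are two cases.

**Case 1: $\rho_0\le\ell$.** Then $\rho,\rho'\le2\ell$. By (5.2) and (5.3),
$$S\big(u_\xi(Y)-u_\xi(Y')\big)\le\tfrac32\big(d_i+\|Y_i-Y_j\|+d'_j\big)\le3(d_i+d'_j)+\tfrac32\ell .$$
By Lemma 5.1, the expectation is at most $9(\rho+\rho')+\frac32\ell\le38\ell$.

**Case 2: $\rho_0>\ell$.** Then $\rho,\rho'\le2\rho_0$. Moreover, $|\ln d_l-\ln d'_l|\le\ell/\rho_0$ for all $l$, so corresponding scores differ by at most $\eta:=\beta\ell/\rho_0$.

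Fix $\xi$. In the integral defining $u_\xi(Y')$, replace each $g^{Y'}_{R'(\theta)}$ by $g^{Y}_{R'(\theta)}$. By (5.1), this changes the value of $S$ by at most $\frac32\ell$.

Both integrals now average the same set function $R\mapsto S(g_R^Y)$, which we decompose by Lemma 5.2. Every set involved contains $i$ or $j$, so we may take $\Delta:=68(d_i+d_j)$. Apply Lemma 5.3 to $W_+$, and apply it to $W_-$ with the two score vectors exchanged. We obtain
$$S\big(u_\xi(Y)-u_\xi(Y')\big)\le\tfrac32\ell+2\eta\Delta\Big(\frac1\gamma+\frac1{\gamma'}\Big).$$

Since $d_j\le d'_j+\ell$, Lemma 5.1 gives $(\mathbb E\,\Delta^2)^{1/2}\le68(3\rho+3\rho'+\ell)=O(\rho_0)$. By the Cauchy–Schwarz inequality and the second part of Lemma 5.1,
$$S\big(u(Y)-u(Y')\big)\le\tfrac32\ell+O\Big(\frac{\beta\ell}{\rho_0}\cdot\rho_0\cdot\frac1{\ln r}\Big)=O\Big(\frac{\log k}{\log r}\Big)\cdot\ell .$$

As $r<k$, the bound in Case 1 is of this form too. This completes the proof. ∎
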